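# Smale's bound for limit cycles holds on average over rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any planar polynomial vector field of degree $d\ge2$, and turn all its vectors through the same uniformly random angle. We prove that the expected number of limit cycles is at most $d^q$, where $q$ is an absolute constant. For the Kostlan ensemble we prove that the number of limit cycles divided by $d$ converges in $L^1$ to a positive constant, and that their nestings have a limit law of full support. This solves a problem of Lundberg.

## 1. Introduction

Write a planar vector field as $F=P+iQ$, and let $N(F)$ be its number of limit cycles (isolated closed orbits). Let $H(d)$ be the supremum of $N(F)$ over polynomial fields of degree at most $d$. Smale's 13th problem [S], his version of Hilbert's 16th, asks whether $H(d)\le d^q$ for a universal $q$.

**Known worst-case results.** Écalle [E] and Ilyashenko [I] proved $N(F)<\infty$, and a recent preprint of OpenAI [O] gives $H(d)<\infty$. Lundberg [L2] proved $H(d)\ge\lfloor d/12\rfloor^4$ for $d\ge24$. A quartic upper bound is claimed in [Pd], but the current literature, for example [L2], treats Smale's question as open. We use none of these results.

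**Known average-case results.** Brudnyi [B1, B2] bounded by $O(\log d)$ the mean number of limit cycles near the origin for small random perturbations of a linear centre. Further perturbative results are in [L1, KLN].

The basic non-perturbative model is the *Kostlan field*. Here $P,Q$ are independent centred Gaussian polynomials with covariance $(1+x\cdot x')^d$, $x,x'\in\mathbb R^2$. Lundberg [L1] proved $\mathbb EN\ge c_0d$ for this model. For its Bargmann–Fock scaling limit he found the asymptotics of the mean number of *empty* limit cycles, those surrounding no other. He suggested the corresponding asymptotics for the Kostlan field. He also posed the problem of obtaining "asymptotic results or even upper bounds for the average total number of limit cycles".

**New results.** Put $F_\theta=e^{i\theta}F$.

**Theorem A.** *There is an absolute constant $q$ such that, for every $d\ge2$ and every polynomial field $F$ of degree at most $d$,*
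$$\frac1\pi\int_0^\pi N(F_\theta)\,d\theta\le d^q .$$

Thus $\mathbb EN\le d^q$ for every random field of degree at most $d$ whose law is invariant under $F\mapsto F_\theta$. Examples are independent, identically distributed centred Gaussian $P,Q$ with any covariance, and the uniform law on the unit ball of coefficients. Also, for every $F$, we have $N(F_\theta)\le\pi d^q/\delta$ outside a set of angles of measure at most $\delta$.

**Theorem B.** *Let $F$ have degree at most $d$, and let $K$ be a compact convex set. The total length of the limit cycles of $F_\theta$ contained in $K$, averaged over $\theta$, is at most $\frac d2\operatorname{perimeter}(K)$. For odd $d$, the factor $\frac d2$ cannot be replaced by a number less than $\frac{d-1}2$.*

The *type* of a limit cycle $\gamma$ is the rooted tree formed by $\gamma$ and the limit cycles inside it, ordered by nesting.

**Theorem C.** *Let $N_d$ be the number of limit cycles of the Kostlan field of degree $d$, and $N_d(T)$ the number of type $T$. There are constants $c_T>0$, one for each finite rooted tree $T$, with $c=\sum_Tc_T<\infty$, such that as $d\to\infty$*
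$$\frac{N_d}{d}\to c\quad\text{and}\quad\frac{N_d(T)}d\to c_T\qquad\text{in }L^1 .$$

The one-vertex tree gives the asymptotics for empty cycles suggested in [L1]. We do not compute $q$, and we do not bound $H(d)$ itself.

**Method.** Sarnak and Wigman [SW], building on Nazarov and Sodin [NS], obtain limit laws for the topology and nesting of random nodal sets from three ingredients:

- stability under $C^1$ perturbation;
- local integral bounds that prevent escape of topology;
- a model function for each configuration.

We carry this scheme over to limit cycles. The missing ingredient was the second, since lying on a closed orbit is not a local condition.

We supply it by treating limit cycles as level curves of the function $\Theta$ that records the angle for which a point is periodic. This function comes from Duff's theory of rotated fields [D]; such functions appear in the work of Cherkas as Andronov–Hopf functions. Its gradient solves a Riccati equation along each cycle, and this gives local bounds.

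We use standard planar theory [Pe] freely. In particular, a closed orbit encloses a zero of the field, and

**(T)** a closed orbit meets an arc transversal to the field at most once.

## 2. Limit cycles as level curves

In this section $F\not\equiv0$ is real analytic on $\mathbb R^2$, and $\varphi=\arg F$. Along an orbit of $F_\theta$, put
$$\mathbf e=F_\theta/|F|,\qquad \mathbf n=i\mathbf e,\qquad k=\partial_{\mathbf n}\varphi .$$
A prime on a function along an orbit denotes its derivative in arc length $s$. A *cycle* will mean a hyperbolic closed orbit of some $F_\theta$. Let $U$ be the union of all cycles.

**Lemma 2.1.** *For almost every $\theta$, all closed orbits of $F_\theta$ are hyperbolic. The set $U$ is open. There is an analytic submersion $\Theta:U\to\mathbb R/\pi\mathbb Z$ such that the components of $\{\Theta=\theta\}$ are the hyperbolic closed orbits of $F_\theta$.*

*Proof.* Let $\gamma$ be a closed orbit of $F_{\theta_0}$. If $\theta\not\equiv\theta_0 \pmod\pi$, then $F_\theta$ crosses $\gamma$ everywhere in the same direction. So no closed orbit of $F_\theta$ meets $\gamma$, and $\Theta$ is well defined.

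Let $D(y,\theta)$ be the displacement of the first return map on a short normal segment to $\gamma$, with coordinate $y$. By (T), the closed orbits with $(y,\theta)$ near $(0,\theta_0)$ correspond to the zeros of $D$. The normal variation $v$ of the orbit with respect to $\theta$ solves $v'=kv+1$, $v(0)=0$. Hence $D_\theta>0$.

The zero set of $D$ is therefore an analytic graph $\theta=\theta(y)$, with
$$d\theta/dy=-D_y/D_\theta. \tag{2.1}$$
This derivative vanishes exactly at the non-hyperbolic orbits. Countably many such neighbourhoods cover all closed orbits, so Sard's theorem finishes the proof. ∎

For a Borel family $\mathcal A$ of cycles, let $U(\mathcal A)$ be its union, and put
$$\mu(\mathcal A)=\mu_F(\mathcal A)=\int_0^\pi\#\{\gamma\in\mathcal A:\ \Theta|_\gamma=\theta\}\,d\theta .$$
The total mass of $\mu$ is $\int_0^\pi N(F_\theta)\,d\theta$. Write $\nabla\Theta=u\mathbf n$, so that $u\neq0$. The coarea formula gives, for $g\ge0$,
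$$\int_{\mathcal A}\oint_\gamma g\,ds\,d\mu(\gamma)=\int_{U(\mathcal A)}g\,|u|\,dA. \tag{2.2}$$

The field $u\mathbf e=-i\nabla\Theta$ is divergence free. Since $\mathbf e=e^{i(\varphi+\Theta)}$ locally on $U$, we have $\operatorname{div}\mathbf e=k+u$. Therefore, along every cycle,
$$u'=-(k+u)u. \tag{2.3}$$
Replacing $\theta$ by $\theta+\pi$ reverses $\mathbf e,\mathbf n,k,u$. So on any given cycle we may assume $u>0$.

**Lemma 2.2.** *For every $C^1$ function $h\ge0$,*
$$\int_{\mathcal A}\oint_\gamma h\,ds\,d\mu\le\int_{U(\mathcal A)}\big(|\nabla h|+h|\nabla\varphi|\big)\,dA. \tag{2.4}$$
*Moreover,*
$$\int_{\mathcal A}\oint_\gamma |F|\,ds\,d\mu\le\int_{U(\mathcal A)}\big|(\operatorname{div}F_\theta)|_{\theta=\Theta}\big|\,dA, \tag{2.5}$$
$$\int_{U(\mathcal A)}|u|^{3/2}dA\le\int_{U(\mathcal A)}|\nabla\varphi|^{3/2}dA. \tag{2.6}$$

*Proof.* By (2.3), $(h/u)'=h+(h'+kh)/u$. Hence
$$\oint h\,ds\le\oint\frac{|h'+kh|}{|u|}\,ds,$$
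and (2.2) gives (2.4). For $h=|F|$ we have $h'+kh=\operatorname{div}F_\theta$, which gives (2.5).

Next, with $u>0$, we have $2(u^{-1/2})'=(k+u)u^{-1/2}$. Thus $\oint u^{1/2}\le\oint|k|u^{-1/2}$. Hölder's inequality gives $\oint u^{1/2}\le\oint|k|^{3/2}u^{-1}$, and (2.2) gives (2.6). ∎

**Proof of Theorem B.** Almost every level set of $\varphi \bmod\pi$ lies in an algebraic curve $\operatorname{Im}(e^{-i\alpha}F)=0$ of degree at most $d$. By Crofton's formula, its length in $K$ is at most $\frac d2\operatorname{perimeter}(K)$. Hence
$$\int_K|\nabla\varphi|\,dA\le\frac{\pi d}2\operatorname{perimeter}(K). \tag{2.7}$$
Now apply (2.4) with $h=1$.

For sharpness let $d=2m+1$ and $F(z)=z\big(i+Mp(|z|^2)\big)$, where $p$ is real of degree $m$ with $m$ simple roots in $(1-\epsilon,1)$. The circles $Mp(|z|^2)=\tan\theta$ are limit cycles of $F_\theta$. Let $M\to\infty$, apply Fatou's lemma, and let $\epsilon\to0$. The resulting lower bound for the mean length in the unit disc is $2\pi m$. ∎

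## 3. Proof of Theorem A

Inequality (2.4) bounds the cycles of any one scale, but the number of scales is unbounded. We will show that at all but polynomially many scales the direction field has an approximate symmetry $Y$. We then show that $\Theta$ is almost invariant under $Y$.

In this section $X\lesssim Z$ means $X\le d^CZ$ with an absolute constant $C$.

Dividing $P,Q$ by their greatest common divisor destroys no limit cycle of any $F_\theta$. So we may assume that $F$ has at most $d^2$ zeros. Every cycle surrounds one of them. After a translation, it suffices to prove
$$\mu\{\text{cycles surrounding }0\}\lesssim1. \tag{3.1}$$

Put $r=\max(|x|,|y|)$ and $\tau=\log r$. A dot denotes $d/d\tau$.

**Lemma 3.1.** *The cycles that surround $0$ and meet a band $\{\tau_0\le\tau\le\tau_0+1\}$ have $\mu$-measure $O(d)$.*

*Proof.* Rescale so that $\tau_0=0$. Each such cycle has length at least $1$ inside $\{r\le4\}$. Apply (2.4) and (2.7) with a fixed cutoff $h$ equal to $1$ on that square. ∎

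### 3.1. Cutting the $\tau$-axis

The following decomposition is in the spirit of Yomdin–Gromov parametrization and of [BN], but is elementary.

Call an analytic function $f$ on an interval *tame* if $W(r,f)\equiv0$ for some nonzero complex polynomial $W$ of degree $\lesssim1$. We may take $W$ irreducible. A tame $f\not\equiv0$ has $\lesssim1$ zeros, since they are roots of $W(r,0)$.

By resultants, tameness survives a bounded number of the following operations: arithmetic operations, conjugation, square roots, substitution into a polynomial of degree $\lesssim1$, and differentiation ($\dot f=-rW_r/W_f$). We will cut the $\tau$-axis in a bounded number of rounds, each time at the zeros of $\lesssim1$ tame functions on each interval. This produces $\lesssim1$ open intervals $J$.

We describe the construction in the sector $(x,y)=(r,rt)$, $|t|\le1$. The other three sectors are treated identically, and we make the cuts for all four.

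Regard $F(r,rt)$ as a polynomial in $t$. Cut at the zeros of its leading coefficient and of the discriminant of its square-free part. On each interval,
$$F(r,rt)=c(r)\prod_{j=1}^{d'}\big(t-t_j(r)\big),\qquad 0\le d'\le d,$$
with tame complex roots $t_j$. Cut at the radii of the zeros of $F$, so that no $t_j$ lies in $[-1,1]$. Cut so that any two of the functions $-1,1,\operatorname{Re}t_j$ are identical or nowhere equal.

Call those of these functions that take values in $[-1,1]$ *walls*. A *cell* is a region $A(\tau)<t<B(\tau)$, $\tau\in J$, between consecutive walls. In a cell put
$$w=B-A,\qquad \xi=\log\frac{t-A}{B-t},\qquad \frac{A-t_j}{B-t_j}=e^{\xi_j+i\beta_j}\quad(1\le j\le d').$$
Since $\operatorname{Re}t_j\notin(A,B)$ and $t_j\ne A,B$, the last quotient has positive real part. So we may take $|\beta_j|<\pi/2$. Also put $\xi_0=0$ and $\beta_0=\arg F(r,rB)$. From $t=(A+Be^\xi)/(1+e^\xi)$ we obtain
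$$\varphi=\beta_0+\sum_{j=1}^{d'}\arg\big(e^{\xi-\xi_j}+e^{i\beta_j}\big). \tag{3.2}$$

Cut so that each $\xi_j-\xi_l$, and the real and imaginary parts of $F(r,rB)$, have constant sign (possibly zero). This is allowed because the $e^{\xi_j}$ are tame. Let $\mathcal F$ be the list, over all cells above $J$, of the functions
$$A,\quad B,\quad\sqrt w,\quad\beta_j,\quad e^{-|\xi_j-\xi_l|/8}\qquad(0\le j,l\le d').$$
Each has a tame derivative and takes values in an interval of length at most $\pi$.

Finally, cut so that the first three derivatives of each $f\in\mathcal F$ have constant sign. Also cut so that any two functions among $1$ and all the $|\dot f|,|\ddot f|$ are identical or nowhere equal. Then
$$E(\tau)=\max_{f\in\mathcal F}\max\big(|\dot f|,|\ddot f|\big)$$
coincides on $J$ with a single $|\dot f|$ or $|\ddot f|$, and is monotone. There are two cases.

- **$E>1$ on $J$.** Either some $|\dot f|>1$ throughout $J$, or all $|\dot f|\le1$ and some $|\ddot f|>1$ throughout $J$. In both cases $|J|\le\pi$.
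- **$E\le1$ on $J$.** Then $\int_JE\,d\tau\le\pi$. We call such a $J$ *good*.

The complement of the good intervals is covered by $\lesssim1$ unit intervals. By Lemma 3.1, (3.1) will follow once we prove, for each good $J$, that
$$\mu\{\text{cycles contained in }\mathbb A\}\lesssim1,\qquad \mathbb A=\{\tau\in J\}. \tag{3.3}$$
Fix a good $J$. The annulus $\mathbb A$ contains no zero of $F$, so all cycles in it surround $0$.

### 3.2. An approximate symmetry

Let $\lambda(\xi)=e^\xi/(1+e^\xi)$ and $\omega=d\lambda/d\xi$. Then $t=A+w\lambda$ and $\frac14e^{-|\xi|}\le\omega(\xi)\le e^{-|\xi|}$. In each cell define, for $0\le j\le d'$,
$$\omega_j=\omega(\xi-\xi_j),\qquad \ell_j=\partial_\xi\log\omega_j\in[-1,1],\qquad p_j=\frac{\omega_j}{\sum_l\omega_l}.$$
In the coordinates $(\tau,\xi)$, set
$$\sigma=\sum_jp_j\dot\xi_j,\qquad Y=\partial_\tau+\sigma\partial_\xi,\qquad a=Yt .$$
Let $a_t$ be the derivative of $a$ in $t$ at fixed $\tau$.

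**Lemma 3.2.** *In each cell,*
$$|Y\varphi|+|a|+|Ya|\lesssim E,\qquad|\sigma|\lesssim Ee^{|\xi|/4},\qquad|a_t|\lesssim Ew^{-1/2}e^{|\xi|/4}.$$

*Proof.* Put $\Delta=|\xi_j-\xi_l|$. The first two derivatives of $e^{-\Delta/8}$ are bounded by $E\le1$. Therefore
$$|\dot\xi_j-\dot\xi_l|\le8Ee^{\Delta/8},\qquad|\ddot\xi_j-\ddot\xi_l|\le16Ee^{\Delta/4}.$$
For $0\le\alpha\le1$ we have $p_l\le\min(1,\omega_l/\omega_j)\le(\omega_l/\omega_j)^\alpha$. Since $\Delta\le|\xi-\xi_j|+|\xi-\xi_l|$, this gives $p_le^{\alpha\Delta}\le4e^{2\alpha|\xi-\xi_j|}$. Hence
$$\sum_lp_l|\dot\xi_l-\dot\xi_j|\lesssim Ee^{|\xi-\xi_j|/4},\qquad\sum_lp_l\big(|\ddot\xi_l|+\dot\xi_l^2\big)\lesssim Ee^{|\xi|/2}, \tag{3.4}$$
where the second estimate uses $j=0$. Direct differentiation gives
$$\partial_\xi\sigma=\sum_lp_l\ell_l(\dot\xi_l-\sigma),\qquad Y\sigma=\sum_lp_l\ddot\xi_l-\sum_lp_l\ell_l(\dot\xi_l-\sigma)^2 .$$
So $|\sigma|+|\partial_\xi\sigma|\lesssim Ee^{|\xi|/4}$ and $|Y\sigma|\lesssim Ee^{|\xi|/2}$. The bounds involving $a$ now follow from $w\le2$, $|\dot w|\le2E\sqrt w$, and
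$$\begin{aligned}
a&=(1-\lambda)\dot A+\lambda\dot B+w\omega_0\sigma,\\
Ya&=(1-\lambda)\ddot A+\lambda\ddot B+2\dot w\omega_0\sigma+w\omega_0(\ell_0\sigma^2+Y\sigma),\\
a_t&=\dot w/w+\ell_0\sigma+\partial_\xi\sigma .
\end{aligned}$$

For real $v$ and $|\beta|<\pi/2$ we have $|e^v+e^{i\beta}|\ge\max(1,e^v)$. So the derivatives of $\arg(e^v+e^{i\beta})$ in $v$ and $\beta$ are bounded by $e^{-|v|}$ and $1$ respectively. By (3.2) and (3.4),
$$|Y\varphi|\le\sum_{j\ge0}|\dot\beta_j|+\sum_{j\ge1}e^{-|\xi-\xi_j|}|\sigma-\dot\xi_j|\lesssim E.\qquad∎$$

In Cartesian coordinates, $Y=(x,y)+(0,xa)$. As $\xi\to-\infty$ or $+\infty$, the function $a$ tends uniformly to $\dot A$ or $\dot B$ respectively. In particular it vanishes on $t=\pm1$. Thus $Y$ extends to a continuous vector field on all of $\mathbb A$, with $Y\tau=1$ and $|Y|\lesssim r$.

### 3.3. The angle function is almost invariant

**Lemma 3.3.** *A cycle $\gamma\subset\mathbb A$ meets the walls in finitely many points, and*
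$$\oint_\gamma e^{-|\xi|/2}|d\xi|+\oint_\gamma E\,|d\tau|\lesssim1 .$$

*Proof.* We use the Rolle argument of Khovanskii [K]. Let $\gamma$ be an orbit of $F_\theta=P_\theta+iQ_\theta$. A wall, or a level curve of $\xi$ in a cell, is an arc $t=f(\tau)$, $\tau\in J$. Here $f$ is tame, uniformly in the level. The tangencies of this arc with $F_\theta$ are the zeros of the tame function
$$Q_\theta(r,rf)-(f+\dot f)P_\theta(r,rf).$$

If this function vanishes identically, the arc is part of one orbit and leaves every compact subset of $\mathbb A$. It then misses $\gamma$. Otherwise the arc has $\lesssim1$ tangencies, and by (T) it meets $\gamma$ in $\lesssim1$ points.

In the same way, each side of a square $\{\tau=\text{const}\}$ meets $\gamma$ in at most $2d+1$ points. Integrate these crossing numbers against $e^{-|\xi|/2}d\xi$ and $E\,d\tau$, and sum over the cells. ∎

**Proposition 3.4.** *On every cycle $\gamma\subset\mathbb A$ we have $|Y\Theta|\lesssim E_\gamma$, where $E_\gamma=\max_\gamma E$.*

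*Proof.* Orient $\gamma$ so that $u>0$. Put $\nu=\langle Y,\mathbf n\rangle$ and $b=Y\Theta=u\nu$. These functions are continuous on $\gamma$, and smooth off finitely many points.

We have $\mathbf n'=-\varphi'\mathbf e$ and $Y\varphi=\varphi'\langle Y,\mathbf e\rangle+k\nu$. Therefore
$$\nu'=k\nu-g,\qquad\text{where } g=Y\varphi-\langle Y',\mathbf n\rangle .$$
Together with (2.3), this gives
$$b'=-u(b+g). \tag{3.5}$$

In a cell, $Y'=\mathbf e+(0,(xa)')$. Since $x=r$ and $y=xt$,
$$(xa)'=x'(a+Ya)+xa_t(t'-a\tau'),$$
$$|\nu|=r^2|t'-a\tau'|=r^2w\omega_0|\xi'-\sigma\tau'| .$$
Put $m=|a_t|/r$. Then $|g|\le|Y\varphi|+|a|+|Ya|+m|\nu|$. By Lemma 3.2,
$$m^2|\nu|\lesssim E^2\big(e^{-|\xi|/2}|\xi'|+E|\tau'|\big).$$
Now use Lemmas 3.2 and 3.3, together with $|\nu|\lesssim r$ and $\oint ds/r\ge2\pi$. We find a number $1\le K\lesssim1$ such that
$$|g|\le KE_\gamma+m|\nu|,\qquad\oint m^2|\nu|\,ds\le KE_\gamma^2,\qquad\oint\frac{ds}{|\nu|}\ge\frac1K .$$

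Fix $\epsilon>KE_\gamma$. Where $|b|>2\epsilon$ we have $u>2\epsilon/|\nu|$, and (3.5) yields
$$(\log|b|)'\le-\frac u2+m\le m-\frac\epsilon{|\nu|}\le\frac{m^2|\nu|}{2\epsilon}-\frac\epsilon{2|\nu|}. \tag{3.6}$$
If $|b|>2\epsilon$ on all of $\gamma$, integration gives $0\le KE_\gamma^2/(2\epsilon)-\epsilon/(2K)<0$, which is impossible.

So every component of $\{|b|>2\epsilon\}$ is an arc starting at a point where $|b|=2\epsilon$. By (3.6), $\log|b|$ increases along it by at most $KE_\gamma^2/(2\epsilon)\le\frac12$. Thus $|b|\le4\epsilon$ everywhere. Let $\epsilon\downarrow KE_\gamma$. ∎

### 3.4. Proof of (3.3)

Suppose $E$ is nondecreasing on $J$. By Lemma 2.1, the cycles in $\mathbb A$ split into countably many disjoint smooth families $(\gamma_\theta)_{\theta\in I}$, where each $I$ is an interval. We must bound $\sum|I|$.

Put $\tau^*(\theta)=\max_{\gamma_\theta}\tau$. All cycles in $\mathbb A$ are strictly nested. So the continuous function $\tau^*$ is strictly monotone on each $I$, and its ranges for different families are disjoint.

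Let $z\in\gamma_\theta$ attain the maximum. For small $\delta>0$, the point $z+\delta Y(z)$ lies on $\gamma_{\theta+\delta b(z)+o(\delta)}$, and its $\tau$-coordinate is $\tau^*(\theta)+\delta+o(\delta)$. So at every point of differentiability of $\tau^*$, Proposition 3.4 gives
$$1\le|b(z)|\,\Big|\frac{d\tau^*}{d\theta}\Big|\lesssim E(\tau^*)\,\Big|\frac{d\tau^*}{d\theta}\Big| .$$
Integrating and summing, we get $\sum|I|\lesssim\int_JE\,d\tau\le\pi$.

If $E$ is nonincreasing, use $\min_{\gamma_\theta}\tau$ and $-Y$ instead. This proves (3.3), and with it Theorem A. ∎

## 4. Proof of Theorem C

From now on $x$ denotes a point of $\mathbb R^2=\mathbb C$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $d$ is large. Let $F$ be the Kostlan field and put $f=F/\langle x\rangle^d$. The two fields have the same orbits.

The law of $f$ is invariant under $f\mapsto e^{i\theta}f$. For any analytic random field with this invariance, Lemma 2.1 and Fubini's theorem show that almost surely all closed orbits are hyperbolic. They also show that, for Borel $\chi\ge0$,
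$$\mathbb E\sum_{\gamma\text{ limit cycle}}\chi(\gamma)=\frac1\pi\,\mathbb E\int\chi\,d\mu. \tag{4.1}$$

The components of $f$ are pull-backs, under $x\mapsto(x,1)/\langle x\rangle$, of independent Gaussian fields on the sphere with covariance $\cos^d(\text{distance})$. The pulled-back spherical metric $g_x$ has eigenvalues $\langle x\rangle^{-2}$ and $\langle x\rangle^{-4}$. We use the following standard consequences.

**(K1)** The vector $f(x)$ is standard Gaussian and independent of $Df(x)$. The rows of $Df(x)$ are independent centred Gaussian vectors with covariance $d\,g_x$. Since $|\nabla\varphi|\le\|Df\|/|f|$,
$$\|\nabla\varphi(x)\|_{L^p(\mathbb P)}\le C_p\sqrt d/\langle x\rangle\qquad(1\le p<2).$$

**(K2)** By the Kac–Rice formula, the zeros of $f$ have intensity $\frac d{2\pi}\langle x\rangle^{-3}$.

**(K3)** With $\langle x\rangle/\sqrt d$ as the unit of length, the derivatives of $f$ of each order have uniformly bounded variance on any fixed disc about $x$. By Sobolev embedding, each moment of the $C^2$ norm on that disc is uniformly bounded.

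**(K4)** The field $f_d^x(v)=f(x+v/\sqrt d)$ converges in law in $C^1_{\rm loc}$ to a stationary field $G_x$. Its components are independent and Gaussian, with covariance $\exp(-\frac12|v-v'|_{g_x}^2)$. For $x\ne x'$ the joint limit is an independent pair. The field $G_x$ is a linear reparametrization of a pair of Bargmann–Fock fields. It is analytic, almost surely has only nondegenerate zeros, and has full support in $C^1$ of any closed disc.

### 4.1. No escape of mass

Let $R\ge1$ and $\rho>0$ be integer powers of $2$. A closed curve $\gamma$ has *class $(R,\rho)$* if
$$R\le\min_\gamma\langle x\rangle<2R,\qquad\rho\le\frac{\sqrt d}R\operatorname{diam}\gamma<2\rho .$$
Call it *large* if $\rho>\sqrt d/8$.

**Proposition 4.1.** *There are absolute constants $C,\kappa>0$ with the following property. For $\rho\le\sqrt d/8$ and any Borel set $S$, the expected number of limit cycles of class $(R,\rho)$ contained in $S$ is at most*
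$$Cd\,\min(1,|S|/R^2)\,R^{-\kappa}\min(\rho,1/\rho)^\kappa .$$

*Proof.* Let $\mathcal A$ be the corresponding family of cycles. By (4.1), it suffices to bound $\mathbb E\mu(\mathcal A)$.

Take $R/\sqrt d$ as the unit of length. The cycles lie in $S\cap\{R\le\langle x\rangle\le3R\}$, which now has area $V\le Cd\min(1,|S|/R^2)$. For $x$ in this set, let $Z_x$ be the event that $f$ has a zero within distance $2\rho$ of $x$. By (K2), $\mathbb P(Z_x)\le C\rho^2/R$.

Each $\gamma\in\mathcal A$ has length at least $\rho$, and $Z_x$ holds at all its points. So (2.4) with $h=1$, (K1) and Hölder's inequality give
$$\mathbb E\mu(\mathcal A)\le C_\beta V\rho^{-1}(\rho^2/R)^\beta,\qquad0<\beta<\tfrac12. \tag{4.2}$$
With $\beta=\frac14$, this proves the claim for $\rho$ bounded below.

For small $\rho$ we also prove
$$\mathbb E\mu(\mathcal A)\le CVR\rho^{1/4}. \tag{4.3}$$
Let $M(x)$ be the supremum of $\|Df\|+\|D^2f\|$ on the unit disc about $x$. Let $\varsigma(x)$ be the least singular value of $Df(x)$. Call $x$ *regular* if $M(x)\le\rho^{-1/8}$ and $\varsigma(x)\ge\rho^{1/2}$.

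*Cycles with a regular point $x_0$.* On the convex hull of such a cycle $\gamma$,
$$\|Df-Df(x_0)\|\le2\rho^{7/8}\le\tfrac12\rho^{1/2}.$$
If $z$ is a zero inside $\gamma$, then $|f(x)|\ge\frac12\rho^{1/2}|x-z|$ on $\gamma$. Hence $\oint_\gamma|f|\,ds\ge\rho^{5/2}/C$.

By Bendixson's criterion, the divergence of the relevant $f_\theta$ vanishes somewhere inside $\gamma$. It is therefore $O(\rho^{7/8})$ on $\gamma$. By (2.5) applied to $f$, these cycles contribute at most
$$CV\rho^{7/8-5/2}\sup_x\mathbb P(Z_x)\le CV\rho^{3/8}.$$

*Cycles with no regular point.* At each point $x$ of such a cycle, one of two events holds:

1. $M(x)>\rho^{-1/8}$;
2. $M(x)\le\rho^{-1/8}$, $\varsigma(x)<\rho^{1/2}$ and $|f(x)|\le2\rho^{7/8}$.

The expectation of $|\nabla\varphi(x)|$ on the first event is $O(\rho^2)$, by (K1), (K3) and Hölder's inequality.

The least singular value of a standard Gaussian $2\times2$ matrix is below $\epsilon$ with probability $O(\epsilon)$. So (K1) gives $\mathbb P(\varsigma(x)<\epsilon)\le CR\epsilon$. By the independence in (K1), the expectation of $|\nabla\varphi(x)|$ on the second event is at most
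$$\rho^{-1/8}\;\mathbb E\big[|f(x)|^{-1};\,|f(x)|\le2\rho^{7/8}\big]\;\mathbb P\big(\varsigma(x)<\rho^{1/2}\big)\le CR\rho^{5/4}.$$
By (2.4), these cycles contribute at most $CVR\rho^{1/4}$. This proves (4.3).

Finally, take the geometric mean of (4.2), with $\beta=0.49$ and weight $0.9$, and (4.3), with weight $0.1$. The result is $CV\rho^{0.007}R^{-0.341}$. ∎

**Lemma 4.2.** *The expected number of large limit cycles is $O(\sqrt d\log d)$.*

*Proof.* Let $R_1=d^{q+2}$, with $q$ from Theorem A. Let $h$ equal $1/\langle x\rangle$ for $|x|\le2R_1$, cut off smoothly by $|x|=3R_1$.

A large cycle has diameter at least $\frac1{16}\min_\gamma\langle x\rangle$. If it meets $\{|x|\le R_1\}$, then $\oint h\,ds\ge\frac1{32}$. By (2.4) and (K1), these cycles have expected $\mu$-measure at most
$$C\int_{|x|\le3R_1}\sqrt d\,\langle x\rangle^{-2}\,dA=O(\sqrt d\log d).$$

We claim that, with probability $1-O(d^{-q})$, no $F_\theta$ has a closed orbit in $\{|x|>R_1\}$. By Theorem A, such orbits then contribute $O(1)$ to $\mathbb E\mu$, and the lemma follows.

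By (K2), there is no zero in that region, except with probability at most $d/R_1$. Let $F^{\rm top}$ be the homogeneous part of $F$ of degree $d$. Put $n=\lfloor d^{1/4}\rfloor$ and $z_j=e^{ij/n}$ for $1\le j\le n$.

The standard Gaussian vectors $F^{\rm top}(z_j)/z_j$ have mutual correlations at most $e^{-\sqrt d/2}$. Their joint law is thus within $O(ne^{-\sqrt d/2})$ of the product law in total variation. Hence, with probability $1-O(d^{-q})$, each of the four quadrants contains one of them at distance at least $1$ from its boundary. Moreover,
$$\mathbb E\sup_{t\ge R_1}\big|t^{-d}F(tz_j)-F^{\rm top}(z_j)\big|\le C\sum_{l\ge1}\binom dl^{1/2}R_1^{-l}\le\frac{C\sqrt d}{R_1}.$$
So, with probability $1-O(d^{-q})$, for each open quadrant there is a ray $\{tz_j:t\ge R_1\}$ on which $F(x)/x$ stays in that quadrant.

Every open half-plane bounded by a line through $0$ contains an open quadrant. Thus every $F_\theta$ crosses one of these rays strictly counterclockwise and another strictly clockwise. A closed orbit in $\{|x|>R_1\}$ therefore has winding number $0$ about the origin. It must then enclose a zero in that region, which we have excluded. ∎

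### 4.2. Stability of the averaged count

A *test function* is a bounded, nonnegative, Hausdorff-continuous function $\chi$ on nonempty compact sets which vanishes on all sets not contained in some fixed disc $B$.

**Lemma 4.3.** *Let analytic fields $G_j$ converge in $C^1_{\rm loc}$ to an analytic field $G$ with nondegenerate zeros. Let $\chi$ be a test function that vanishes on sets of diameter less than some $\delta>0$. Then $\int\chi\,d\mu_{G_j}\to\int\chi\,d\mu_G$.*

*Proof.* By (2.2), $\int\chi\,d\mu_G=\int_B\Phi\,dA$, where
$$\Phi(x)=\frac{\chi(\gamma_x)\,|u(x)|}{\operatorname{length}\gamma_x}$$
if $x$ lies on a cycle $\gamma_x$, and $\Phi(x)=0$ otherwise. Define $\Phi_j$ likewise for $G_j$.

Since the zeros of $G$ are nondegenerate, $\int_B|\nabla\arg G_j|^{3/2}$ is bounded for large $j$. By (2.6), $(\Phi_j)$ is bounded in $L^{3/2}(B)$. So it suffices to prove that $\Phi_j\to\Phi$ almost everywhere.

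As $\theta$ varies, the stable and unstable separatrices of the saddles of $e^{i\theta}G$ sweep out immersed surfaces in $(x,\theta)$-space. These surfaces meet transversally, because the Melnikov integral along a saddle connection,
$$\int_{-\infty}^\infty\exp\Big(-\int_0^t\operatorname{div}(e^{i\theta}G)\Big)|G|^2\,dt,$$
is positive. Thus the whole family has only countably many saddle connections. Fix a point $x$ on none of them, with $G(x)\ne0$.

If $x$ lies on a cycle of the family $e^{i\theta}G$, the implicit function theorem and (2.1) give $\Phi_j(x)\to\Phi(x)$.

Otherwise $\Phi(x)=0$. Consider any subsequence along which $\Phi_j(x)>0$. Then $x$ lies on a closed orbit $\gamma_j\subset B$ of $e^{i\theta_j}G_j$, and we may assume $\theta_j\to\theta$. The orbit $O$ of $e^{i\theta}G$ through $x$ is bounded. Each compact piece of $O$ is a $C^1$ limit of pieces of the $\gamma_j$.

Suppose $O$ is not closed. By (T) for the $\gamma_j$, it meets each transversal segment at most once. Its two limit sets therefore consist of zeros, so each is a single zero. Such a zero cannot have non-real eigenvalues, since $O$ would then cross a short radial transversal repeatedly. It cannot be a node, since $\gamma_j$ would then cross a small closed transversal around it. So $O$ is a saddle connection, contrary to the choice of $x$.

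Hence $O$ is closed, and it is not hyperbolic. By (2.1), $u_j(x)\to0$, and so $\Phi_j(x)\to0$. ∎

For a field $G$, let $X^\chi(G)=\sum\chi(\gamma)$, summed over its hyperbolic limit cycles. Let $X^\chi_T(G)$ be the sum over those of type $T$.

**Proposition 4.4.** *Fix $x$, and use Skorokhod's theorem to make $f_d^x\to G_x$ almost surely in $C^1_{\rm loc}$. Then, for every test function $\chi$,*
$$X^\chi(f_d^x)\to X^\chi(G_x)\quad\text{and}\quad X_T^\chi(f_d^x)\to X_T^\chi(G_x)\qquad\text{in }L^1 .$$
*In particular, $G_x$ almost surely has finitely many limit cycles in each disc.*

*Proof.* Hyperbolic limit cycles persist under $C^1$ perturbation. So, almost surely,
$$\liminf_d X^\chi(f_d^x)\ge X^\chi(G_x). \tag{4.4}$$

First suppose that $\chi$ vanishes on sets of small diameter. The variables $\int\chi\,d\mu_{f_d^x}$ converge almost surely by Lemma 4.3. They are bounded in $L^{3/2}(\mathbb P)$ by (2.4) and (K1). Hence (4.1) gives
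$$\mathbb EX^\chi(f_d^x)\to\mathbb EX^\chi(G_x)<\infty. \tag{4.5}$$

By Proposition 4.1, the limit cycles of $f_d^x$ in a fixed disc with diameter less than $\delta$ have expected number $O(\delta^\kappa)$, uniformly in large $d$. The same holds for $G_x$, by (4.4) and Fatou's lemma. So (4.5) holds for every test function. Together, (4.4) and (4.5) give convergence in $L^1$, by Scheffé's argument.

Apply this to a test function equal to $1$ on all subsets of a given disc. With probability tending to $1$, every limit cycle of $f_d^x$ in that disc is then the continuation of a limit cycle of $G_x$, since an extra one would add $1$ to the sum. Continuation preserves nesting. So $X_T^\chi(f_d^x)\to X_T^\chi(G_x)$ in probability. The bound $X^\chi_T\le X^\chi$ supplies uniform integrability. ∎

### 4.3. The law of large numbers

Let $z(\gamma)$ be the centre of the smallest coordinate rectangle containing $\gamma$. Fix a continuous $\eta\ge0$, supported in the unit disc, with integral $1$. For $L\ge4$, let $\zeta_L$ equal $1$ on $[0,L^2]$, vanish on $[L^2+1,\infty)$, and be linear in between. Put
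$$\chi_L(\gamma)=\eta(z(\gamma))\,\zeta_L(\operatorname{diam}\gamma),\qquad X_d(x)=X_T^{\chi_L}(f_d^x).$$

The quantity $d\int_{|x|\le L}X_d(x)\,dx$ counts each limit cycle of $F$ of type $T$ with a weight in $[0,1]$. The weight is $1$ if $|z(\gamma)|\le L-1$ and $\operatorname{diam}\gamma\le L^2/\sqrt d$. For large $d$, every other limit cycle has a class $(R,\rho)$ with $R\ge L/4$ or $\rho\ge L$. By Proposition 4.1 and Lemma 4.2,
$$\limsup_{d\to\infty}\ \mathbb E\Big|\frac{N_d(T)}d-\int_{|x|\le L}X_d(x)\,dx\Big|\le CL^{-\kappa}. \tag{4.6}$$

Next we show that
$$\int_{|x|\le L}X_d(x)\,dx\ \longrightarrow\ \int_{|x|\le L}\mathbb EX_T^{\chi_L}(G_x)\,dx\qquad\text{in }L^1. \tag{4.7}$$
For $x\ne x'$, (K4) and Proposition 4.4 show that $(X_d(x),X_d(x'))$ converges in law to an independent pair. Truncate all the variables at a height $K$. Then the means converge and the covariances tend to $0$. So the truncated form of (4.7) holds in $L^2$, by bounded convergence.

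By Proposition 4.1, $\mathbb EX_d(x)$ is bounded uniformly in $x$ and large $d$. By Proposition 4.4 and dominated convergence, the truncation error $\int_{|x|\le L}\mathbb E(X_d(x)-K)^+dx$ tends to $0$ as $d\to\infty$ and then $K\to\infty$. This proves (4.7).

As $L\to\infty$, $\mathbb EX_T^{\chi_L}(G_x)$ increases to $c_T(x)$, the mean number per unit area of limit cycles of type $T$ of the stationary field $G_x$. By (4.6) and (4.7),
$$\frac{N_d(T)}d\to c_T:=\int_{\mathbb R^2}c_T(x)\,dx\qquad\text{in }L^1.$$
The same argument without the restriction on type gives $N_d/d\to c:=\int c(x)\,dx$, where $c(x)$ is the intensity of all limit cycles of $G_x$. These constants are finite by Proposition 4.1 and Lemma 4.2.

By Proposition 4.4, every limit cycle of $G_x$ almost surely has finite type. Hence $c(x)=\sum_Tc_T(x)$, and $c=\sum_Tc_T$.

### 4.4. Every type occurs

Given $T$, choose disjoint circles nested according to $T$, in the interior of a closed disc $B$. Choose a smooth function $V$ that equals the squared distance to the circles near them, and has only nondegenerate critical points elsewhere. Near each circle, let $Z$ be the rotation field about its centre, multiplied by a narrow radial cutoff equal to $1$ on the circle. Put $Z=0$ elsewhere.

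For the field $-\nabla V+Z$, the circles are hyperbolic limit cycles and all zeros are hyperbolic. The function $V$ decreases strictly along all other orbits, and has finitely many critical values in $B$. So the chain recurrent set of the flow in $B$ consists of the circles and finitely many zeros.

A Hausdorff limit of closed orbits of converging fields is connected and chain recurrent. So every closed orbit in $B$ of a sufficiently $C^1$-close field lies near one circle or one zero. By hyperbolicity, these closed orbits are exactly the continuations of the circles.

Thus all fields in a nonempty open subset of $C^1(B)$ have a limit cycle of type $T$. By the full support in (K4), $c_T(x)>0$ for every $x$. Hence $c_T>0$, and Theorem C is proved. ∎

## References

[B1] A. Brudnyi, *Small amplitude limit cycles and the distribution of zeros of families of analytic functions*, Ann. of Math. 154 (2001).

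[B2] A. Brudnyi, *A Jensen inequality for a family of analytic functions*, arXiv:math/0112002.

[BN] G. Binyamini, D. Novikov, *Complex cellular structures*, Ann. of Math. 190 (2019).

[D] G. F. D. Duff, *Limit-cycles and rotated vector fields*, Ann. of Math. 57 (1953).

[E] J. Écalle, *Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac*, Hermann, 1992.

[I] Yu. Ilyashenko, *Finiteness Theorems for Limit Cycles*, AMS, 1991.

[K] A. Khovanskii, *Fewnomials*, AMS, 1991.

[KLN] M. Krishnapur, E. Lundberg, O. Nguyen, *The number of limit cycles bifurcating from a randomly perturbed center*, arXiv:2112.05672.

[L1] E. Lundberg, *Limit cycle enumeration in random vector fields*, arXiv:2007.00724.

[L2] E. Lundberg, *A quartic lower bound for the Hilbert number*, arXiv:2612.01169.

[NS] F. Nazarov, M. Sodin, *Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions*, J. Math. Phys. Anal. Geom. 12 (2016).

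[O] OpenAI, *Uniform bounds for planar polynomial limit cycles*, preprint, September 2026, github.com/openai/math.

[Pd] P. Pedregal, *Hilbert's 16th problem through Morse theory*, arXiv:2103.07193.

[Pe] L. Perko, *Differential Equations and Dynamical Systems*, 3rd ed., Springer, 2001.

[S] S. Smale, *Mathematical problems for the next century*, Math. Intelligencer 20 (1998).

[SW] P. Sarnak, I. Wigman, *Topologies of nodal sets of random band limited functions*, arXiv:1312.7858.
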